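\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\bfr{{\bf R}}
\def\hess{{\rm Hess}}
\def\hull{{\rm hull}}
\def\ohull{{\rm ohull}}
\def\dv{{\rm div}\,}
\def\tr{{\rm tr}}
\def\e{\epsilon}
\def\g{\gamma}
\def\la{\lambda}
\def\na{\nabla}
\def\tg{\tilde g}
\def\pf{\noindent{\bf Proof}: }
\def\qed{\hfill\rule{8pt}{8pt}\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Minimal spheres, convex functions, and the Riemannian center of mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compact Riemannian manifold is simple if it has strictly convex boundary, no trapped geodesics and no conjugate points. We prove that in every dimension $n\geq3$, each simple metric is a uniform limit of simple metrics containing a strictly stable minimal $(n-1)$-sphere. Thus a simple manifold need not carry a strictly convex function, and it can contain a finite set in which every point is the Riemannian center of mass of its near neighbors. This settles a question that arises both in the theory of the center of mass and in the boundary rigidity problem.

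A second construction gives a compact convex body without extreme points, inside a convex ball that misses the curvature hypothesis of W.~S.~Kendall's uniqueness theorem by an arbitrarily small amount. We also answer questions of Groisser on centers of mass and convex hulls.
\end{abstract}

\section{Introduction.}

The purpose of this article is to show that uniqueness of geodesics does not force a Riemannian manifold to have the convexity properties on which nonlinear averaging depends.

The problem is suggested by Groisser's study \cite{groisser} of the Riemannian averaging algorithm. Let $\mu$ be a probability distribution supported on a subset $Q$ of a convex set. A center of mass of $\mu$ is a zero of the vector field
\[
Y_Q(p)=\int_Q\exp_p^{-1}(q)\,d\mu(q),
\]
which is minus the gradient of $f_Q=\frac12\int_Q d(\cdot,q)^2d\mu(q)$. The definition uses only uniqueness of geodesics. However, the theorems of Karcher \cite{karcher}, W.~S.~Kendall \cite{kendall1}, Groisser, and Afsari \cite{afsari} also require $Q$ to lie in a {\em regular} ball. This is a ball whose radius $\rho$ is less than the injectivity radius at its center and satisfies $\rho\Delta^{1/2}<\pi/2$, where $\Delta\geq0$ bounds the sectional curvature from above.

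The most basic consequence of regularity is that the ball carries a {\em strictly convex function}, a smooth function with positive-definite Hessian. Such a function decreases under averaging. It is the reason that an average lies ``within'' the data, and that there is no finite set in which each point is an average of the others. It also rules out the continuous analogs of such a set, namely closed minimal submanifolds and nonconstant harmonic maps from closed manifolds. One would like to know whether convexity of the region is by itself enough to produce such a function. The natural setting for the question is the following.

\begin{defn}{\rm
A compact connected Riemannian manifold with boundary is {\em simple} if its boundary has positive-definite second fundamental form, every maximal geodesic has finite length, and no geodesic contains a pair of conjugate points.}
\end{defn}

A simple manifold is diffeomorphic to a closed ball. Any two of its points are joined by exactly one geodesic, which is minimal and depends smoothly on its endpoints. Simplicity is preserved by a small enlargement of the manifold and by a $C^2$-small change of the metric. For these standard facts see \cite{PSU}, Chapter 3. In particular the interior of a simple manifold is strongly convex in the sense of \cite{groisser}.

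Kendall's ``propeller'' \cite{kendall2}, a surface with unique geodesics but non-unique centers of mass, disproved a conjecture of \'Emery \cite{emery} about convex functions on $M\times M$. But a strictly convex function on $M$ itself exists for every simple surface \cite{BGL}. It also exists for every simple manifold that has no focal points or has non-negative curvature; see \cite{PSUZ}, \S2. Gulliver \cite{gulliver} showed that focal points can occur in the absence of conjugate points. Bangert and R\"ottgen \cite{BR} found a convex 4-ball with no closed geodesic and no strictly convex function, but it contains a trapped geodesic.

To the author's knowledge it has remained open whether every simple manifold of dimension at least three carries a strictly convex function. The question has become prominent through the work of Uhlmann and Vasy \cite{UV} and of Stefanov, Uhlmann and Vasy \cite{SUV}, who proved boundary rigidity for manifolds with a strictly convex foliation. A positive answer would have brought Michel's conjecture \cite{michel}, that all simple manifolds are boundary rigid, within the scope of their theorem.

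Our main result shows that the answer is negative, and that the failure is far from exceptional.

\begin{theorem}\label{main}
Let $(M,g)$ be a simple manifold of dimension $n\geq3$. There are simple metrics $\tg$ on $M$, arbitrarily $C^0$-close to $g$ and equal to $g$ outside an arbitrarily thin collar of $\partial M$, such that the interior of $(M,\tg)$ contains

(a) an embedded, strictly stable, minimal $(n-1)$-sphere, and

(b) a compact domain $\Omega$ whose boundary has negative mean curvature.

\noindent Every metric sufficiently $C^3$-close to $\tg$ is also simple and has properties (a) and (b). In particular there are real-analytic examples.
\end{theorem}

Here and below, second fundamental forms and mean curvatures are signed so as to be positive on the boundary of a Euclidean ball.

\begin{cor}\label{maincor}
Each manifold $(M,\tg)$ in Theorem \ref{main} has the following properties.

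(a) For every $D>0$ there is a finite set $Q\subset\Omega$ such that each $p\in\Omega$, and in particular each point of $Q$, is the center of mass of a probability distribution on $(Q-\{p\})\cap B_D(p)$.

(b) It has no strictly convex function and no strictly convex foliation.

(c) If $n=3$, it is the target of a nonconstant harmonic map from $S^2$, and of a discontinuous weakly harmonic map from the Euclidean 3-ball.

(d) It is isometric to a domain in a closed $n$-manifold with Anosov geodesic flow, and to a domain in a complete simply connected $n$-manifold without conjugate points.
\end{cor}

Part (c) should be compared with the regularity theorem of Hildebrandt, Kaul and Widman \cite{HKW} for maps into regular balls. Part (b) does not decide Michel's conjecture, but it shows that the conjecture cannot be proved by producing convex foliations.

The metrics in Theorem \ref{main} have large curvature. One might hope that a convex ball behaves well as long as $\rho\Delta^{1/2}$ is close to $\pi/2$. A different construction shows that it does not.

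\begin{theorem}\label{second}
Let $n\geq3$ and $\Delta>1$. Each of the following occurs in some simple $n$-manifold that is a geodesic ball of radius less than $\pi/2$, with sectional curvature less than $\Delta$:

(a) four distinct points with $\sum_j\exp_{q_i}^{-1}(q_j)=0$ for $i=1,\dots,4$;

(b) a compact convex domain with smooth boundary and no extreme point;

(c) three-point sets $Q$, of arbitrarily small diameter, whose Riemannian average does not lie in the convex hull of $Q$.
\end{theorem}

Groisser proved that the center of mass lies in $\ohull(Q)$, the intersection of the open strongly convex supersets of $Q$. He suggested that the same should hold for the convex hull itself (\cite{groisser}, end of \S3), and part (c) shows that it does not. Two other questions from the same section are answered in Proposition \ref{slab}.

The idea behind Theorem \ref{main} is to tilt the tangent planes of the hypersurfaces parallel to $\partial M$ by a rapidly oscillating, non-integrable amount. A curve can follow the tilted planes at no cost, since the oscillations cancel along it. A hypersurface cannot follow them, and so acquires extra area. Oscillations whose squares have a prescribed mean go back to Nash \cite{nash}, and our treatment of the geodesic equation is a form of the classical averaging method used for Kapitza's pendulum.

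The plan of the paper is as follows. Theorem \ref{main} is proved in \S\ref{spheres}, and Corollary \ref{maincor} in \S\ref{averaging}. In \S\ref{almost} we construct almost regular balls containing a round sphere with prescribed second fundamental form. In \S\ref{hulls} we deduce Theorem \ref{second} and discuss convex hulls. Two technical lemmas are proved in the appendix (\S\ref{appendix}).

\section{Minimal Spheres in Simple Manifolds}\label{spheres}

Call a sequence of functions on a compact interval {\em weakly null} if it is uniformly bounded and its integrals over every subinterval tend to zero. The product of a weakly null sequence with a uniformly convergent sequence of continuous functions is weakly null.

The first lemma supplies the oscillations. It is the only place in the proof of Theorem \ref{main} where the dimension matters.

\begin{lemma}\label{forms}
Let $(N,g_0)$ be a closed Riemannian manifold of dimension at least two, and let $H$ be a smooth positive function on $N$. For small $\e>0$ and all $\omega\geq1$ there are smooth 1-forms $\eta=\eta_{\e,\omega}$ on $N$ with the following properties, in which all norms and derivatives refer to the metric $G=\e^{-2}g_0$.

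(a) $|\eta|+|\dv\eta|\leq C$ and $\|\eta\|_{C^3}\leq C_\omega$, where $C$ is independent of $\e$ and $\omega$, and $C_\omega$ is independent of $\e$.

(b) Consider a sequence of pairs $(\e,\omega)$ with $\omega\to\infty$, and a sequence of curves $x:[-S,S]\to N$ with $|\dot x|\to1$ and $|\na_{\dot x}\dot x|\to0$ uniformly. Then $\eta(\dot x)$, $(\dv\eta)\circ x$ and $(H-|\eta|^2)\circ x$ are weakly null.
\end{lemma}

The second lemma isolates the leading term in the curvature of a thin layer. We write $R(X,Y)$ for $\langle R(X,Y)Y,X\rangle$.

\begin{lemma}\label{curv}
Let $g=dt^2+g_t$ be a metric on the product of a compact interval and a closed manifold $N$, and fix a finite atlas on $N$. Let $\tg=dt^2+g_t+h_t$, with $|h|\leq\frac12$. Suppose that $m_1$ bounds the components of $h$ and their first derivatives, and that $m_2$ bounds all their second derivatives other than $\partial_t^2h$. Then, with $Z=dt(X)Y-dt(Y)X$,
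\[
\left|\tilde R(X,Y)-R(X,Y)+\tfrac12(\partial_t^2h)(Z,Z)\right|
\leq C(m_1+m_1^2+m_2)|X|^2|Y|^2,
\]
where $C$ depends only on $g$ and the atlas.
\end{lemma}

Now let $(M,g)$ be simple, with $n\geq3$, and enlarge it slightly to a simple manifold $(M_1,g)$. Let $N=\partial M$, and let $t$ be the signed distance to $N$, positive in $M$. On a thin collar $|t|\leq t_0$ we have $g=dt^2+g_t$. The level sets of $t$ have positive-definite second fundamental forms $A_t=-\frac12\partial_tg_t$. If $dv_t$ is the volume density of $g_t$, their mean curvatures are $H_t=-\partial_t\log dv_t$.

Fix a smooth function $\Phi$ with compact support in $(0,1)$ whose derivative $\la=\Phi'$ satisfies
\begin{equation}\label{profile}
(\la\la')(\tfrac12)=1,\qquad (\la\la')'(\tfrac12)>0 .
\end{equation}
Let $\eta$ be given by Lemma \ref{forms} with $H=H_0$, and let $\na^s\eta$ be its symmetrized covariant derivative. Put
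\[
y=t/\e^2,\qquad H_*=H_{\e^2/2},\qquad
B=\Phi(y)\na^s\eta+\tfrac12\la(y)^2\,\eta\otimes\eta .
\]
We call the set $\{0\leq y\leq1\}$ the {\em layer}. For $\e$ small in terms of $\omega$, define $\tg_t$ to be the metric on $N$ that is conformal to $g_t+2\e^4B$ and has volume density
\[
\exp\left(\tfrac12\e^2\la(y)^2H_*\right)dv_t .
\]
Let $\tg=dt^2+\tg_t$ in the layer, and $\tg=g$ elsewhere. This metric is smooth and agrees with $g$ near $\partial M$. The level sets of $t$ now have mean curvature
\begin{equation}\label{meancurv}
\tilde H_t=H_t-(\la\la')(y)H_* .
\end{equation}

\medskip\noindent{\bf Notation.}
For the rest of this section, constants $C,c>0$ are independent of $\e$ and $\omega$, and constants $C_\omega$ are independent of $\e$. We let $\omega\to\infty$ through a sequence. We choose $\e=\e(\omega)$ so small that $\e\to0$ and $C_\omega\e\to0$ for each of the finitely many constants $C_\omega$ below. The symbol $o(1)$ refers to this limit, and in Lemma \ref{equations} it is uniform over all geodesics.
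\medskip

Measure tensors on the layer by their $C^2$ norms with respect to $y$ and $G$. In this norm $\e^{-2}g_t=G+O(\e^2)$ and $H_*=H+O(\e^2)$. The volume density of $g_t+2\e^4B$ is $(1+\e^2\tr_GB)\,dv_t$, up to a relative error at most $C_\omega\e^4$. Solving for the conformal factor gives
\begin{equation}\label{expansion}
\tg_t=g_t+2\e^4W,\qquad W=B+\sigma G+E,\qquad \|E\|_{C^2}\leq C_\omega\e^2,
\end{equation}
where
\begin{equation}\label{sigma}
\sigma=\frac1{n-1}\left(\tfrac12\la(y)^2(H-|\eta|^2)-\Phi(y)\,\dv\eta\right).
\end{equation}
Note that $\sigma$, $\sigma_y$ and $\sigma_{yy}$ are bounded independently of $\omega$. In a fixed atlas with coordinates $x$, the components of $h=2\e^4W$ satisfy
\begin{equation}\label{sizes}
|\partial_t^i\partial_x^jh|\leq C_\omega\,\e^{2-2i-j}\qquad(i+j\leq2).
\end{equation}
Hence $\tg\to g$ uniformly, and the Christoffel symbols of $\tg$ are bounded by $C_\omega$.

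Let $\g$ be a unit-speed geodesic of $\tg$, written as $(t,x)$ in the collar. On $\g$, $t$ and $x$, a prime denotes the derivative with respect to arclength. A dot denotes the (covariant) derivative with respect to $s=\mbox{arclength}/\e$. Thus $t'=\e\dot y$ and $t''=\ddot y$, and
\begin{equation}\label{accel}
|\dot x|_G=|x'|_{g_0}\leq C,\qquad |\na_{\dot x}\dot x|_G\leq C_\omega\e .
\end{equation}
Along $\g$ define
\begin{equation}\label{variables}
e=\eta(\dot x),\qquad p=\dot y-\la e,\qquad a=\la'e,\qquad
q=\la''pe-\sigma_{yy}|\dot x|_G^2 .
\end{equation}
The functions $a$ and $q$ vanish outside the layer. By Lemma \ref{forms}(a) we have $|e|+|a|\leq C$ and $|q|\leq C(1+|p|)$.

\begin{lemma}\label{equations}
(a) In the collar,
\begin{equation}\label{system}
\dot y=p+\la e,\qquad
\dot p=-A_t(x',x')-\la'ep+\sigma_y|\dot x|_G^2+o(1).
\end{equation}
In particular $|\dot y-p|\leq C$ and $|\dot p|\leq C(1+|p|)$.

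(b) Let $\g$ be a compact geodesic segment, and let $L$ be the set of times at which it is in the layer. Let $V$ be a piecewise smooth vector field along $\g$ that vanishes at the endpoints, and put $v=dt(V)$. Then the rescaled index form $I(V)=\int(|\dot V|^2-\e^2\tilde R(V,\g'))\,ds$ satisfies
\begin{equation}\label{index}
I(V)=\int|\dot V-av\,\partial_t|^2-\int_Lqv^2
-\int_{L^c}\e^2R(V,\g')+o(1)\int_L(1+|p|)|V|^2 .
\end{equation}
\end{lemma}

\pf (a) The geodesic equation $t''=\frac12(\partial_t\tg_t)(x',x')$ reads
\[
\ddot y=-A_t(x',x')+W_y(\dot x,\dot x).
\]
By (\ref{accel}) we have $\dot e=\na^s\eta(\dot x,\dot x)+o(1)$, so
\[
W_y(\dot x,\dot x)=\la\dot e+\la\la'e^2+\sigma_y|\dot x|_G^2+o(1).
\]
Substituting into $\dot p=\ddot y-\la\dot e-\la'(p+\la e)e$, we find that the terms in $\dot e$ and $e^2$ cancel. What remains is (\ref{system}).

(b) By Lemma \ref{curv} and (\ref{sizes}), in the layer
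\[
-\e^2\tilde R(V,\g')=W_{yy}(\e Z,\e Z)+o(1)|V|^2,\qquad Z=v\g'-t'V .
\]
Here $|\e Z-v\dot x|_G\leq C|t'||V|$, and $|t'|\leq\min(1,C\e(1+|p|))$. Hence the right-hand side is $W_{yy}(\dot x,\dot x)v^2+o(1)(1+|p|)|V|^2$. Since $\dot a=\la'\dot e+\la''(p+\la e)e$, we have
\[
W_{yy}(\dot x,\dot x)=\la'\dot e+(\la'^2+\la\la'')e^2+\sigma_{yy}|\dot x|_G^2+o(1)
=\dot a+a^2-q+o(1).
\]
Finally $\int\dot av^2=-2\int av\dot v$, and $\dot v=\langle\dot V,\partial_t\rangle+o(1)|V|$ because the Christoffel symbols are bounded by $C_\omega$. Completing the square gives (\ref{index}).
\qed

The point of the lemma is that $\dot e$, which can be as large as $\omega$, appears in neither (\ref{system}) nor (\ref{index}).

\begin{prop}\label{simple}
For all sufficiently large $\omega$, $(M,\tg)$ is simple.
\end{prop}

\pf The boundary is strictly convex, since $\tg=g$ near it. If the proposition is false, then along a subsequence there are maximal geodesics $\g$ of $(M,\tg)$, each of which has infinite length or contains conjugate points. Each $\g$ meets the layer, because $g$ has no trapped geodesics. Passing to a further subsequence, we may assume that $\inf_L|p|$ either stays bounded or tends to infinity.

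\medskip
{\em Case 1: $\inf_L|p|$ stays bounded.} Choose the origin of $s$ so that $\g(0)$ is in the layer and $p(0)$ stays bounded, and continue $\g$ into $M_1$. On any fixed interval $[-S,S]$, the geodesic eventually stays in the collar. By Lemma \ref{equations}(a), $y$ and $p$ are uniformly bounded and uniformly Lipschitz there. So we may assume that they converge uniformly on compact intervals, to functions $y_\infty$ and $p_\infty$.

Since $t'=\e\dot y\to0$, we have $|\dot x|_G\to1$, and eventually $A_t(x',x')\geq c$ on $[-S,S]$, with $c$ independent of $S$. By (\ref{accel}), Lemma \ref{forms}(b) applies to the curves $x$. In view of (\ref{sigma}) and (\ref{variables}), the sequences $\la e$, $\la'ep$, $\sigma_y|\dot x|_G^2$ and $q$ are weakly null. Integrating (\ref{system}) and passing to the limit, we obtain
\[
\dot y_\infty=p_\infty,\qquad \dot p_\infty\leq-c .
\]
Hence $y_\infty(\pm S)<0$ for some $S$. Therefore the original maximal geodesic in $M$ is eventually defined on a subinterval of $[-S,S]$, and so has finite length.

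It must then contain conjugate points. Extending a Jacobi field by zero, we get a field $V$ with $I(V)=0$ and $\int|\dot V|^2=1$. The functions $|V|$ are uniformly bounded. The functions $v$ are bounded in $H^1[-S,S]$, so we may assume that they converge uniformly. Thus the last three terms of (\ref{index}) tend to zero, and so
\[
\int|\dot V-av\,\partial_t|^2\to0 .
\]
Now $|\dot V|\leq C|V|+|\dot V-av\,\partial_t|$, and $V$ vanishes at $-S$. By Gronwall's inequality $|V|\to0$ uniformly. It follows that $\int|\dot V|^2\to0$, a contradiction.

\medskip
{\em Case 2: $\inf_L|p|\to\infty$.} Let $s_0\in L$ and $P=|p(s_0)|$. By Lemma \ref{equations}(a), for $|s-s_0|\leq2/P$ both $|p|$ and $|\dot y|$ lie between $P/2$ and $2P$. So each visit to the layer is a crossing from one side to the other, and takes time at most $2/P$. One side of the layer is $\partial M$. On the other side $\g$ is a geodesic of $g$, which must return to the layer. Thus $\g$ has finite length, and consists of a crossing, a middle segment that is a $g$-geodesic, and a second crossing.

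Let $V$ be a field as in Lemma \ref{equations}(b), and let $J$ be the time interval of either crossing. Since $V$ vanishes at one end of $J$,
\[
\int_J|V|^2\leq4P^{-2}\int_J|\dot V|^2 .
\]
On $J$ we also have $|a|\leq C$ and $|q|+|p|\leq CP$. So (\ref{index}) gives
\begin{equation}\label{fast}
I(V)=(1+o(1))\int|\dot V|^2-\int_{L^c}\e^2R(V,\g'),
\end{equation}
uniformly in $V$.

Let $\g_0$ be the $g$-geodesic that has the same parameter interval as $\g$ and agrees with $\g$ on the middle segment. It eventually lies in $M_1$. Using parallel frames that agree on the middle segment, transplant $V$ to a field $V_0$ along $\g_0$. Its rescaled index form $I_g(V_0)$ also has the form (\ref{fast}).

Now $I_g(V_0)\geq c\int|\dot V_0|^2$, with a single $c>0$ for all geodesic segments of $(M_1,g)$. Indeed this inequality is invariant under affine reparametrization, and the geodesics $[0,1]\to M_1$, constant ones included, form a compact family. Their index forms on $H^1_0$ vary continuously, and each is positive-definite and a compact perturbation of the inner product. We conclude that eventually $I(V)\geq\frac c2\int|\dot V|^2$ for all $V$. So $\g$ has no conjugate points, again a contradiction.
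\qed

\noindent{\bf Proof of Theorem \ref{main}}: Take $\omega$ large, so that $\tg$ is simple and as close to $g$ as required. The hypersurface $\Sigma=\{y=\frac12\}$ is diffeomorphic to the sphere $\partial M$. It is minimal by (\ref{profile}) and (\ref{meancurv}). If $\tilde A$ is its second fundamental form, the traced Riccati equation gives
\[
|\tilde A|^2+\widetilde{\rm Ric}(\partial_t,\partial_t)=\partial_t\tilde H_t
=\partial_tH_t-\e^{-2}(\la\la')'(\tfrac12)H_*<0
\]
on $\Sigma$, for small $\e$. Hence the Jacobi operator of $\Sigma$ is positive-definite, which is (a). The same inequality shows that $\tilde H_{t_1}<0$ for $t_1$ slightly larger than $\e^2/2$. The domain $\Omega$ enclosed by $\{t=t_1\}$ satisfies (b).

Simplicity and (b) are open conditions on the metric. So is (a), by the Implicit Function Theorem, since the Jacobi operator is invertible.
\qed

\section{Averaging Points in a Simple Manifold}\label{averaging}

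In this section $M$ is simple, and $\Omega$ is a compact domain in its interior whose boundary has negative mean curvature.

\begin{prop}\label{balanced}
For every $D>0$ there is a finite set $Q\subset\Omega$ such that, for each $p\in\Omega$, the origin of $T_pM$ is interior to the convex hull of
\[
\{\exp_p^{-1}(q)\mid q\in Q,\ 0<d(p,q)<D\}.
\]
\end{prop}

\pf Fix $p\in\Omega$ and let $E_p=\exp_p^{-1}(\Omega\cap B_D(p))$. We claim that $E_p$ lies in no closed half-space whose boundary passes through the origin. This is clear if $p$ is an interior point. If $p\in\partial\Omega$, then $E_p$ contains a positive multiple of every inward-pointing vector. So the only candidate is $\{\langle\cdot,\nu\rangle\leq0\}$, where $\nu$ is the outward unit normal.

Let $A$ be the second fundamental form of $\partial\Omega$. Choose a curve $c$ in $\partial\Omega$ with $c(0)=p$ and $A(c'(0),c'(0))<0$. For small $s\neq0$,
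\[
\langle\exp_p^{-1}(c(s)),\nu\rangle=-\tfrac12A(c'(0),c'(0))s^2+O(s^3)>0 .
\]
This proves the claim.

By compactness of the unit sphere in $T_pM$, some finite subset $\exp_p^{-1}(Q_p)$ of $E_p$ also lies in no such half-space. The same set $Q_p$ works for all points near $p$. Cover $\Omega$ by finitely many of these neighborhoods, and let $Q$ be the union of the corresponding sets $Q_p$. Deleting the zero vector from a set does not affect whether it lies in one of these half-spaces, so the proposition follows.
\qed

Following \cite{UV,SUV}, by a {\em strictly convex foliation} of $M$ we mean a smooth function $F$ and a number $T$ with two properties. First, on $\{F>T\}$ we have $dF\neq0$, and $\hess(F)$ is positive-definite on $\ker dF$. Second, $\{F\leq T\}$ has empty interior. (We do not need any condition at $\partial M$.) A strictly convex function gives such a foliation, with $T=\min F$.

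\begin{prop}\label{nofol}
If $(F,T)$ has the first of these properties, then $\Omega\subset\{F\leq T\}$.
\end{prop}

\pf Otherwise $F|_\Omega$ has a maximum value greater than $T$, at a point $p$. Since $dF_p\neq0$, we have $p\in\partial\Omega$ and ${\rm grad}\,F=|dF|\nu$ there. The Hessian of $F|_{\partial\Omega}$ at $p$ is $\hess(F)-|dF|A$, and it is negative-semidefinite. So $A$ is positive-definite at $p$, contradicting $\tr A<0$.
\qed

\noindent{\bf Proof of Corollary \ref{maincor}}: (a) We may assume $D$ so small that, for each $p\in\Omega$, the ball $B_D(p)$ is strongly convex and regular, with $D\Delta^{1/2}<\pi/4$. Proposition \ref{balanced} gives a distribution on $(Q-\{p\})\cap B_D(p)$ whose vector field $Y$ vanishes at $p$. By Karcher's theorem (\cite{groisser}, Theorem 3.6) this is the only zero in $B_D(p)$. It is the primary center of mass in the sense of \cite{groisser}, Corollary 3.13.

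(b) This follows from Proposition \ref{nofol}.

(c) A conformal parametrization $\varphi:S^2\to\Sigma$ of the minimal sphere is harmonic. The map $x\mapsto\varphi(x/|x|)$ has finite energy on the 3-ball and is harmonic away from the origin. Since a point has zero capacity, it is weakly harmonic.

(d) We use a theorem of Chen, Erchenko and Gogolev \cite{CEG}. It states that a compact Riemannian manifold with strictly convex spherical boundary, no conjugate points, and hyperbolic (possibly empty) trapped set embeds isometrically, with codimension zero, in a closed manifold with Anosov geodesic flow. This applies to $(M,\tg)$. The closed manifold has no conjugate points \cite{kling}, and the ball $M$ lifts to its universal cover.
\qed

\section{Balls that are almost regular}\label{almost}

Let $g_S$ be the metric of the unit sphere $S=S^{n-1}$. All great circles below have unit speed.

\begin{defn}{\rm
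A smooth symmetric 2-tensor $b$ on $S$ is {\em admissible} if $\int_0^\pi b(c',c')\sin s\,ds>0$ for every great circle $c(s)$ in $S$.}
\end{defn}

\begin{theorem}\label{flex}
Let $b$ be admissible. For all small $\e>0$ there is a simple geodesic ball, of radius less than $\pi/2$ and sectional curvature at most $1+O(\e)$, in which a smaller concentric sphere $\Sigma$ has induced metric $g_S$ and second fundamental form $\e b$.

If $b\geq0$, then the closed ball $\Omega$ bounded by $\Sigma$ is convex, and a geodesic segment in $\Omega$ that meets $\Sigma$ at a non-endpoint lies in $\Sigma$.
\end{theorem}

\pf After multiplying $b$ by a positive constant, we may assume that $\beta=g_S-b\geq0$. Write the metric of $S^n$ as $g_0=dr^2+\sin^2r\,g_S$, and regard $\beta$ as a tensor on $S^n$ minus the poles.

By compactness there is $a\in(0,1)$ such that $\int_0^\pi\beta(c',c')\sin s\,ds\leq2-12a$ for all great circles in the equator. Let $\chi:S^n\to[0,1]$ be a smooth function that equals 1 near the equator and is supported in a band around it. If the band is thin enough, then for every great circle $c$ of $S^n$,
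\begin{equation}\label{Pc}
P_c=1-\chi\beta(c',c')\quad\mbox{satisfies}\quad\int_0^\pi P_c(s)\sin s\,ds\geq6a .
\end{equation}
To see this, take a convergent sequence of counterexamples as the band shrinks. If the limit circle lies in the equator, we contradict the choice of $a$. Otherwise $\chi\beta(c',c')\to0$ boundedly almost everywhere, which is also impossible. Fix such a $\chi$.

Next fix a smooth convex function $k_0$ that vanishes on $[0,\infty)$ and satisfies $-k_0'(-a/2)\,g_S\geq\beta$. Given a small $\delta>0$, choose a smooth function $f$ such that $f(u)=u$ on a neighborhood of $(-\infty,0]$, $f(u)=0$ for $u\geq\delta$, and
\[
|f'|\leq1,\qquad |uf''(u)|\leq\delta .
\]
The usual logarithmic cutoff does this. For $u>0$ take $f(u)=u\zeta(\tau\log(u/\delta))$, where $\tau>0$ is small and $\zeta$ decreases from 1 on $(-\infty,-1]$ to 0 on $[0,\infty)$. We will choose $\delta$ first and then $\e$; constants $C$ depend on neither.

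Put $u=\cos r-\e$ and $k(u)=\e^2k_0(u/\e)$. On the ball $M=\{u\geq-a\e/2\}$ define
\[
g=g_0+2\e f(u)\beta+2k(u)g_S .
\]
Then $r$ is still the distance from the pole, and $\|g-g_0\|_{C^1}\leq C\e$. The spheres about the pole have second fundamental forms
\[
A_r=\sin r\,\big((u+\e-k')g_S-\e f'\beta\big).
\]
This is positive-definite on $\partial M$. On $\Sigma=\{u=0\}$ it equals $(1-\e^2)^{1/2}\e b$, and the induced metric there is $(1-\e^2)g_S$.

From $\hess(u)=-\cos r\,dr^2-\sin r\,A_r$ we get
\[
\hess(u)=-(u+\e)g+\e(f'\sin^2r+2f\cos r)\beta+(k'\sin^2r+2k\cos r)g_S .
\]
On $M$ we have $f'\sin^2r\leq\chi$, $|f|\leq\delta$, $k'\leq0$ and $k\cos r\leq C\e^3$. A unit-speed geodesic $\g:[0,\ell]\to M$ with $\ell\leq\pi$ is within $C\e$, in the $C^1$ sense, of a great circle $c$. So for small $\delta$ and $\e$, the function $y=u\circ\g$ satisfies
\begin{equation}\label{yineq}
y''+y\leq-\e P_c+a\e .
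\end{equation}

Define
\[
\phi(s)=a+\Lambda\sin s+\int_0^s\sin(s-s_1)\,(P_c(s_1)-3a)\,ds_1 ,
\]
so that $\phi''+\phi=P_c-2a$. The integral vanishes at $s=0$, is non-negative at $s=\pi$ by (\ref{Pc}), and has derivative bounded by $C$. Hence there is a constant $\Lambda$, independent of $c$, $\delta$ and $\e$, for which $a\leq\phi\leq C$ on $[0,\pi]$. By (\ref{yineq}), the function $w=y+\e\phi$ satisfies
\begin{equation}\label{wineq}
w>0,\qquad w''+w\leq-a\e\qquad\mbox{on }[0,\ell].
\end{equation}
If $\ell=\pi$, this contradicts $\int_0^\pi(w''+w)\sin s\,ds=w(0)+w(\pi)$. Thus all geodesics in $M$ are shorter than $\pi$.

At each point let $K$ be the larger of 1 and the maximal sectional curvature. Then $K=1$ where $u>\delta$. Elsewhere Lemma \ref{curv} applies with $m_1,m_2\leq C\e$, and since $k''\geq0$ it gives $K\leq1+C\e(1+|f''|)$. Therefore
\[
K-1\leq C_\delta\e,\qquad (K-1)u\leq C\delta\e .
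\]
For small $\delta$ and then small $\e$ it follows that $(K-1)w<a\e$. By (\ref{wineq}), $w''+Kw<0$.

Suppose that a nonzero normal Jacobi field along $\g$ has two consecutive zeroes. Between them its norm $j$ satisfies $j''+Kj\geq0$, so $j'w-jw'$ is increasing. But $j'w-jw'$ has a positive limit at the first zero and a negative limit at the second. This contradiction shows that $(M,g)$ is simple. Its radius is at most $\pi/2-\e/2$, so the metric $(1-\e^2)^{-1}g$ has all the properties in the first assertion.

Now suppose that $b\geq0$. Then $\hess(u)\leq0$ at points of $\Sigma$, so $\hess(u)\leq C_1u\,g$ on $\Omega$ for some constant $C_1$. Along a geodesic in $\Omega$ we thus have $y\geq0$ and $y''\leq C_1y$. If $y$ vanishes at a non-endpoint then so does $y'$, and $y\equiv0$ by Gronwall's inequality.

Consequently, among pairs of interior points of $\Omega$, those whose connecting geodesic stays in the interior form a set that is closed as well as open. It contains the diagonal, and hence all pairs. Taking limits, we see that $\Omega$ is convex.
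\qed

\section{The center of mass and the convex hull}\label{hulls}

In the setting of Theorem \ref{flex}, a curve in $\Sigma$ is a geodesic of the ambient ball if and only if it is a great-circle arc $c$ with $b(c',c')\equiv0$. Recall that a point of a convex set is {\em extreme} if it is interior to no geodesic segment contained in the set.

\medskip\noindent{\bf Proof of Theorem \ref{second}}:
(a) Let $q_1,\dots,q_4$ be the vertices of a regular tetrahedron inscribed in a great 2-sphere of $S$, and let $Z$ be the union of the six minimal arcs joining them. These arcs lie on six different great circles, so $Z$ contains no great semicircle. If $\psi\geq0$ is smooth and vanishes exactly on $Z$, then $b=\psi g_S$ is admissible. In the resulting ball the six arcs are geodesics. At each vertex three of them meet, with equal lengths and at angles of $2\pi/3$. This proves (a).

(c) In the same ball, let $Q$ consist of one point on each of the three arcs at $q_1$, all at the same small distance from $q_1$. The Riemannian average of $Q$ is $q_1$. A geodesic contained in $\Sigma$ lies in a single one of the six arcs, and so does not join two points of $Q$. By the last assertion of Theorem \ref{flex}, the set $(\Omega-\Sigma)\cup Q$ is convex. It contains $Q$ but not $q_1$.

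(b) For a unit vector $e\in\bfr^n$ define a tensor on $S$ by
\[
b_e(v,v)=(1-\langle x,e\rangle^2)|v|^2-\langle v,e\rangle^2,\qquad v\in T_xS .
\]
Along a great circle $c$, the number $b_e(c',c')$ is the squared distance from $e$ to the plane of $c$. Let $e_1,e_2,e_3$ be orthonormal. For $i=1,2$ let $U_i$ be the union of the open caps of radius $\frac1{10}$ about $\pm e_i$. Let $U_0$ be the complement of the four concentric closed caps of radius $\frac15$. Choose smooth functions $\psi_i\geq0$ that are positive exactly on $U_i$, and put
\[
b=\psi_0b_{e_1}+\psi_1b_{e_2}+\psi_2b_{e_3}\geq0 .
\]

Suppose that $b(c',c')\equiv0$ on a closed semicircle. The semicircle meets $U_0$, so its plane contains $e_1$. It therefore meets $U_1$, so its plane contains $e_2$. It therefore meets $U_2$, so its plane contains $e_3$, which is absurd. Thus $b$ is admissible.

The sets $U_i$ have disjoint closures. Hence each point of $\overline{U_i}$ is interior to a short arc, on a great circle through $e_{i+1}$, along which $b(c',c')\equiv0$. Near every other point $b$ vanishes. So no point of $\Sigma$, and hence no point of the convex set $\Omega$, is extreme.
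\qed

In \cite{groisser}, \S3, Groisser also raised two further questions. One is how far the center of mass selected by the convex hull agrees with the one selected by global minimization. The other is whether $\ohull(Q)\subset\overline{\hull(Q)}$ whenever $Q$ has an o-hull and the latter set is compact. Both are answered by an elementary example, in which the threefold configuration is suggested by Kendall's propeller \cite{kendall2}.

\begin{prop}\label{slab}
There are a simple 3-manifold $M$ and a set $Q$ of three equally weighted interior points such that $\hull(Q)$ is compact and contains exactly one zero of $Y_Q$, but contains no local minimum of $f_Q$. Moreover $\ohull(Q)\not\subset\hull(Q)$.
\end{prop}

\pf Let $T\subset\bfr^2$ be a closed equilateral triangle with center $0$ and circumradius $\ell=1.6>\pi/2$, and let $Q$ be its vertex set. Its diameter is less than $2.8$. Choose a function $\phi$ on $\bfr^2$ with positive-definite Hessian such that $\phi<0$ on $T$ and $\{\phi\leq0\}$ has diameter less than $2.9$. For small $\delta>0$, give $\bfr^2\times\bfr$ the metric
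\[
g=w(z)^2|dx|^2+dz^2,\qquad w(z)=1-\frac{z^2}2+\frac{z^4}{4\delta^2}.
\]
On $\{|z|\leq2\delta\}$ this is within $O(\delta)$ of the Euclidean metric in $C^1$. Its sectional curvatures there lie between $-w''/w$ and $-(w'/w)^2$, and so are at most $1+O(\delta^2)$.

The function $F_1=\phi+z^2$ is strictly convex on $\{\phi\leq0,\ |z|\leq2\delta\}$. The function $F_2=z^2-4\delta^2$ has Hessian $2dz^2+2zww'|dx|^2$, which is positive-definite for $|z|>\delta$. Let
\[
M=\{e^{\Lambda F_1}+e^{\Lambda F_2}\leq1\},
\]
with $\Lambda$ large. This is a smooth ball containing $T\times\{0\}$ in its interior. Its boundary is strictly convex, because the second summand is negligible in $C^2$ where $z^2\leq2\delta^2$. Geodesics in $M$ are close to straight lines, and so are shorter than 3. Since the curvature is less than $(\pi/3)^2$, there are no conjugate points, and $M$ is simple.

The slice $M\cap\{z=0\}$ is flat, totally geodesic and convex. Hence $\hull(Q)=T$, and $0$ is the only zero of $Y_Q$ in the slice. Along a geodesic in the slice, $\sin s\,\partial_z$ is a Jacobi field. So the eigenvalues of $\hess(f_Q)$ at $0$ are $1$, $1$ and $\ell\cot\ell<0$. This proves the first assertion. It also shows that the set $Z$ of the remaining zeroes of $Y_Q$ in $M$ is compact.

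Let $U\supset Q$ be open and strongly convex, and contained in the interior of $M$. Let $p$ minimize $f_Q$ on $\overline U$. Then $p\neq0$, since $0\in U$ is not a local minimum. Also $\langle Y_Q(p),\exp_p^{-1}(q)\rangle\leq0$ for each $q\in Q$, and summing over $q$ gives $Y_Q(p)=0$. Thus $\overline U$ meets $Z$.

The family of such sets $U$ is closed under finite intersections, so some $p\in Z$ lies in every $\overline U$. By strong convexity, the geodesic from $0$ to $p$, with $p$ removed, lies in every $U$. So it lies in $\ohull(Q)$, but it does not lie in the slice.
\qed

\section{Appendix}\label{appendix}

\subsection{Proof of Lemma \ref{forms}}

All distances and derivatives refer to $G$. As $\e\to0$, the metric on balls of any fixed radius tends smoothly to the Euclidean metric in normal coordinates, uniformly in the center. The bounds below are therefore independent of $\e$.

Let $\{p_\alpha\}$ be a maximal 1-separated subset of $N$, and put $B_\alpha=B_2(p_\alpha)$. Each $B_\alpha$ meets a bounded number of the others. So we can choose uniformly bounded integers $k_\alpha\geq0$ that are different for any two distinct intersecting balls. Choose smooth functions $\chi_\alpha$, supported in $B_{3/2}(p_\alpha)$ and with uniformly bounded derivatives of each order, such that $\sum\chi_\alpha^2=2H$.

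Let $p_\alpha'$ be a point at distance 3 from $p_\alpha$, and let $\theta_\alpha=\frac12d(p_\alpha',\cdot)^2$. For small $\e$,
\begin{equation}\label{phase}
0.9\,G\leq\hess(\theta_\alpha)\leq1.1\,G\qquad\mbox{on }B_\alpha .
\end{equation}
Take normal coordinates at $p_\alpha'$ in which $p_\alpha=(3,0,\dots,0)$. Since $\dim N\geq2$ we can form the field $x^1\partial_2-x^2\partial_1$. It annihilates $\theta_\alpha$ and is bounded away from zero on $B_\alpha$. Let $\xi_\alpha$ be the unit 1-form dual to its direction. Put $\varphi_\alpha=2^{k_\alpha}\theta_\alpha$ and
\[
\eta=\sum_\alpha\chi_\alpha\cos(\omega\varphi_\alpha)\,\xi_\alpha .
\]
Because $\langle\xi_\alpha,d\varphi_\alpha\rangle=0$, we have
\[
\dv\eta=\sum_\alpha\cos(\omega\varphi_\alpha)\,\dv(\chi_\alpha\xi_\alpha),
\]
and (a) follows.

For (b), expand $|\eta|^2$ by the product formula for cosines. The terms that do not oscillate add up to $\frac12\sum\chi_\alpha^2=H$. Consider a time interval of length at most $\frac1{10}$. If the curve meets the support of $\chi_\alpha$ during this interval, then it stays in $B_\alpha$ throughout. So on this interval each of the three functions in (b) is a sum of a bounded number of terms $\psi(s)\cos(\omega\varphi(x(s)))$. Here $\psi$ and $\dot\psi$ are uniformly bounded, and $\varphi$ is one of $\varphi_\alpha$, $2\varphi_\alpha$, or $\varphi_\alpha\pm\varphi_\beta$ with $k_\alpha>k_\beta$.

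In every case (\ref{phase}) gives $\hess(\varphi)\geq0.7\,G$. Hence eventually
\[
\frac{d^2}{ds^2}\,\varphi(x(s))=\hess(\varphi)(\dot x,\dot x)+d\varphi(\na_{\dot x}\dot x)\geq\tfrac12 .
\]
By van der Corput's lemma (\cite{stein}, Chapter VIII, \S1.2), the integral of such a term over any subinterval is at most $C\omega^{-1/2}(\sup|\psi|+\int|\dot\psi|)$ in absolute value. This tends to zero.
\qed

\subsection{Proof of Lemma \ref{curv}}

Extend $X$ and $Y$ to fields with constant components in a product chart. The coordinate formula for the curvature tensor is
\[
R(X,Y)=\partial_X\partial_Y\,g(X,Y)-\tfrac12\partial_X^2\,g(Y,Y)-\tfrac12\partial_Y^2\,g(X,X)+\Gamma ,
\]
where $\Gamma$ is quadratic in the first derivatives of $g$, with coefficients depending smoothly on $g$. When $g$ is replaced by $\tg$, the term $\Gamma$ changes by at most $C(m_1+m_1^2)|X|^2|Y|^2$. The second derivatives of $h$ other than $\partial_t^2h$ contribute at most $Cm_2|X|^2|Y|^2$. The remaining terms are
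\[
dt(X)dt(Y)\,\partial_t^2h(X,Y)-\tfrac12dt(X)^2\,\partial_t^2h(Y,Y)-\tfrac12dt(Y)^2\,\partial_t^2h(X,X),
\]
and their sum is $-\frac12(\partial_t^2h)(Z,Z)$.
\qed

\end{document}
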